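\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ncd}{(\mathbb{C}^d)_{\rm nc}}
\newcommand{\Idem}{\operatorname{Idem}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\col}{\operatorname{col}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Oka Principle in Free Noncommutative Function Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
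\maketitle
\tableofcontents

\section{Introduction}

Our aim is to establish the Oka--Grauert principle for functions of free noncommuting variables. On the natural domains of the theory, analytic and continuous vector bundles have the same classification, and the groups of analytic and of continuous invertible functions have the same homotopy type. The principle turns out to hold for every operator algebra.

Noncommutative (nc) functions were introduced by J.~L.~Taylor \cite{T1,T2} as a basis for a spectral theory of noncommuting operators. Kaliuzhnyi-Verbovetskyi and Vinnikov \cite{KVV} built the local theory. Its central fact is that a function on matrices of all sizes which respects intertwinings is analytic as soon as it is locally bounded.

In several complex variables the local theory is followed by a global one, which says when analytic objects exist. On a pseudoconvex domain the Cauchy--Riemann equation can always be solved. By Grauert's theorem \cite{Gr}, the only obstructions to the corresponding multiplicative problems are topological. Novodvorskii \cite{No} and Taylor \cite{T3} gave the latter fact a Banach algebra form, which extends the theorems of Shilov and Arens--Royden: the Gelfand transform of a commutative Banach algebra is an isomorphism on K-theory.

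The classical proofs glue local solutions in a space of fixed dimension. An nc domain has levels of unbounded dimension, and the solutions on different levels have to be compatible and uniformly bounded. We replace gluing by a Hahn--Banach argument, which produces bounded functions that respect intertwinings. The theorem of \cite{KVV} then makes these functions analytic.

We next fix the terminology, state the results, and give an overview. Earlier work, and the ideas that we borrow from it, are discussed in a short section at the end.

\subsection{NC domains, nc functions, and Oka pairs}
Let $\ncd=\coprod_{n\ge1}(\C^{n\times n})^d$, with $\|X\|=\max_j\|X_j\|$. An \emph{nc set} is a nonempty subset $\Gamma=\coprod_n\Gamma_n$ that is closed under direct sums. The direct sum of $m$ copies of $X$ is denoted by $X^{(m)}$. We write $T\colon X\to Y$, and call the scalar matrix $T$ an \emph{intertwiner}, if $TX_j=Y_jT$ for all $j$.

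A function $f$ on $\Gamma$ with values in $\C^{k\times k}$ always sends $\Gamma_n$ to $\C^{n\times n}\otimes\C^{k\times k}$, and we write $T$ for $T\otimes I_k$. We put $\|f\|_\Gamma=\sup_{X\in\Gamma}\|f(X)\|$. We call $f$
\begin{itemize}
\item an \emph{nc function} if $Tf(X)=f(Y)T$ whenever $T\colon X\to Y$ and $X,Y\in\Gamma$; equivalently, if $f$ respects direct sums and similarities \cite[Proposition 2.1]{KVV};
\item an \emph{nc $*$-function} if $f$ respects direct sums and unitary similarities.
\end{itemize}
Polynomials in $x_1,\dots,x_d$ are nc functions, and polynomials in these variables and their adjoints are nc $*$-functions. If the levels of $\Gamma$ are open, then a bounded nc function is analytic on each level \cite[Theorem 7.2]{KVV}. \emph{Uniform continuity} will always refer to a modulus of continuity that does not depend on the matrix size.

An \emph{nc domain} is an nc set $\Omega$ that has open levels, is invariant under unitary similarities, and contains $X$ and $Y$ whenever it contains $X\oplus Y$. It is \emph{pseudoconvex} if every level $\Omega_n$ is a pseudoconvex open subset of $\C^{dn^2}$, not necessarily connected. Examples are the open matrix convex sets and the polyhedra $\{X\colon\|Q(X)\|<1\}$, where $Q$ is a matrix of nc polynomials.

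By a \emph{pair} $(\cA,\cB)$ we mean a unital $C^*$-algebra $\cB$ together with a closed subalgebra $\cA$ that contains the unit and generates $\cB$ as a $C^*$-algebra. For a unital Banach algebra $\cR$, let $\Idem_k(\cR)$ and $\GL_k(\cR)$ be the sets of idempotent and of invertible elements of $\cR^{k\times k}$. We call $(\cA,\cB)$ an \emph{Oka pair} if, for every $k\ge1$, the inclusions
\[
\Idem_k(\cA)\subseteq\Idem_k(\cB),\qquad \GL_k(\cA)\subseteq\GL_k(\cB)
\]
are weak homotopy equivalences. As $k\to\infty$, the path components of $\Idem_k(\cR)$ become the isomorphism classes of finitely generated projective $\cR$-modules, that is, of ``vector bundles''. So for an Oka pair, extension of scalars is a bijection between these classes over $\cA$ and over $\cB$. The topological K-groups $K_0$ and $K_1$ of the two algebras also agree.

\subsection{The main results}
Let $H^\infty(\Omega)$ be the algebra of bounded scalar nc functions on $\Omega$. Let $C^*(\Omega)$ be the $C^*$-algebra that it generates inside the bounded nc $*$-functions.

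\begin{thm}\label{thm:domain}
For every pseudoconvex nc domain $\Omega$, $(H^\infty(\Omega),C^*(\Omega))$ is an Oka pair. If $\Omega$ is bounded, then $C^*(\Omega)$ contains every uniformly continuous nc $*$-function on $\Omega$.
\end{thm}

On the analogues of Stein compacta, the continuous side of the principle involves no analyticity at all. For a bounded, unitarily invariant nc set $\Gamma$, let $\Gamma^\epsilon$ consist of the points at distance less than $\epsilon$ from a point of $\Gamma$ of the same size. We call $\Gamma$ a \emph{Stein nc set} if for every $\epsilon>0$ there exist $\delta>0$ and a pseudoconvex nc domain $\Omega$ with $\Gamma^\delta\subseteq\Omega\subseteq\Gamma^\epsilon$. Closed bounded matrix convex sets are Stein, and so are the free annuli $\{X\colon\|X_j^{\pm1}\|\le R\text{ for all }j\}$, $R\ge1$. Let $\cC(\Gamma)$ be the algebra of all uniformly continuous scalar nc $*$-functions on $\Gamma$. Let $\cA(\Gamma)$ be the uniform closure on $\Gamma$ of the nc functions that are defined and bounded on some $\Gamma^\epsilon$.

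\begin{thm}\label{thm:stein}
For every Stein nc set $\Gamma$, $(\cA(\Gamma),\cC(\Gamma))$ is an Oka pair.
\end{thm}

If operators are admitted as points, no geometric hypothesis is left. A unital \emph{operator algebra} $\cA$ is a closed unital subalgebra of a $C^*$-algebra. Its maximal $C^*$-cover $C^*_{\max}(\cA)$ is the $C^*$-algebra generated by $\cA$ to which every unital completely contractive representation of $\cA$ extends as a $*$-representation \cite{Bl}. One thinks of these representations as the points of a space, of $\cA$ as the analytic functions on it, and of $C^*_{\max}(\cA)$ as the continuous ones.

More generally, we call a pair $(\cA,\cB)$ \emph{hereditary} if it has the following property. For every unital $*$-representation $\pi$ of $\cB$ and every closed subspace $M\ne0$ invariant under $\pi(\cA)$, there is a $*$-representation $\pi_M$ of $\cB$ on $M$ with $\pi_M(a)=\pi(a)|_M$ for $a\in\cA$.

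\begin{thm}\label{thm:opalg}
\begin{enumerate}
\item For every unital operator algebra $\cA$, $(\cA,C^*_{\max}(\cA))$ is an Oka pair.
\item For every hereditary pair $(\cA,\cB)$, the inclusion induces isomorphisms $K_i(\cA)\cong K_i(\cB)$, $i=0,1$.
\end{enumerate}
\end{thm}

Part (1) is a noncommutative form of the Novodvorskii--Taylor theorem, and it holds in each matrix size, without stabilization. Part (2) contains the computation of the K-groups of the Toeplitz, Cuntz--Toeplitz, and Toeplitz--Pimsner algebras; see Section \ref{sec:appl}.

The same tools settle the additive problem. An \emph{nc $(0,1)$-form} on $\Omega$ is a sequence of smooth $(0,1)$-forms on the levels $\Omega_n$, with values in $\C^{n\times n}$, such that $(X,Z)\mapsto\alpha(X)(Z)$ respects direct sums and unitary similarities. Here $Z\in(\C^{n\times n})^d$ is the tangent vector, and $\bar\partial u(X)(Z)=\partial_{\bar t}\,u(X+tZ)|_{t=0}$.

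\begin{thm}\label{thm:dbar}
Let $\alpha$ be an nc $(0,1)$-form on a pseudoconvex nc domain $\Omega$, with $\bar\partial\alpha=0$ on every level. Assume that
\[
C:=\tfrac12\sup\{\|\alpha(X)(X'-X'')\|\colon n\ge1,\ X,X',X''\in\Omega_n\}<\infty .
\]
Then there is a smooth nc $*$-function $u$ on $\Omega$ with $\bar\partial u=\alpha$ and $\|u\|_\Omega\le C$.
\end{thm}

The estimate depends neither on the matrix size nor on the number of variables, and it is sharp. Its commutative analogue is false, with any constant, even on smoothly bounded pseudoconvex domains in $\C^3$ \cite{Si}.

\subsection{An overview}
Section \ref{sec:abstract} derives the Oka principle from two linear conditions on a pair. Up to a small error, every matrix over $\cB$ is a Schur complement of a matrix $L=a+b^*$ with $a,b$ over $\cA$. The conditions say that an invertible $L$ of this form acquires a positive real part after multiplication, on the right or on the left, by a matrix over $\cA$. The admissible multipliers form a convex set, and this lets us handle parameters. One of the conditions gives the principle after stabilization, and the other removes the stabilization.

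The conditions hold because the compression of $a+b^*$ to an invariant subspace is its value at another point, and is therefore still invertible. We carry this out for operator algebras in Section \ref{sec:opalg}. For matrices two more facts are needed, and Section \ref{sec:psc} proves them. Pseudoconvexity forces an nc domain to contain the restrictions of its points to kernels of intertwiners, and these kernels alone determine the distance to the nc functions. Theorems \ref{thm:domain} and \ref{thm:stein} follow in Section \ref{sec:oka}, and Theorem \ref{thm:dbar} in Section \ref{sec:dbar}.

\section{Pluriharmonic matrices and idempotents}\label{sec:abstract}

In this section $(\cA,\cB)$ is a pair, and $\cB$ is represented faithfully on a Hilbert space. We write $T>0$ if $T$ is positive and invertible, and $\re T=(T+T^*)/2$. Thus $\re T>0$ if and only if $\|I-\epsilon T\|<1$ for some $\epsilon>0$. A matrix is called \emph{pluriharmonic} if its entries lie in $\cA+\cA^*$. We consider two conditions.
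\begin{itemize}
\item[(R)] For every $n$ and every pluriharmonic $L\in\GL_n(\cB)$ there is $f\in\cA^{n\times n}$ with $\re(Lf)>0$.
\item[(L)] For every $n$ and every pluriharmonic $L\in\GL_n(\cB)$ there is $f\in\cA^{n\times n}$ with $\re(fL)>0$.
\end{itemize}

\begin{thm}\label{thm:abstract}
If {\rm(R)} holds, then the inclusion induces isomorphisms $K_i(\cA)\cong K_i(\cB)$, $i=0,1$. If both {\rm(R)} and {\rm(L)} hold, then $(\cA,\cB)$ is an Oka pair.
\end{thm}

\subsection{Adapted idempotents and linearization}

\begin{lem}\label{lem:inverse}
\begin{enumerate}
\item If {\rm(R)} holds, a square matrix over $\cA$ that is invertible over $\cB$ is invertible over $\cA$.
\item If {\rm(L)} holds, a rectangular matrix over $\cA$ that is left invertible over $\cB$ is left invertible over $\cA$.
\end{enumerate}
\end{lem}
\begin{proof}
A matrix $T$ over $\cA$ with $\re T>0$ is invertible over $\cA$, by the Neumann series. For (1), apply this to $T=af$, where $a$ is the given matrix and $f$ comes from (R). In (2) we have $a^*a>0$, so the pluriharmonic matrix $L=\left[\begin{smallmatrix}I&a\\a^*&0\end{smallmatrix}\right]$ is invertible. If $\re(fL)>0$, then the lower right block $f_{21}a$ of $fL$ satisfies $\re(f_{21}a)>0$. Hence $f_{21}a$ is invertible over $\cA$.
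\end{proof}

Let $s\in\cB^{n\times n}$ be Hermitian. An idempotent $e\in\cB^{n\times n}$ is \emph{adapted} to $s$ if $\re(s(2e-I))>0$. We have
\[
\re(s(2e-I))=e^*se-(I-e)^*s(I-e).
\]
So $e$ is adapted to $s$ if and only if there is $\delta>0$ with $\langle sv,v\rangle\ge\delta\|v\|^2$ on $\ran e$ and $\langle sv,v\rangle\le-\delta\|v\|^2$ on $\ker e$. In particular, every idempotent $e$ is adapted to $e+e^*-I$. The next lemma is the classical inertia theorem.

\begin{lem}\label{lem:inertia}
Let $s=s^*$ and $\re(sf)>0$. Then $s$ is invertible, and $f$ has no spectrum on the imaginary axis. The Riesz idempotent $\varepsilon(f)$ of $f$ for the right half-plane is adapted to $s$.
\end{lem}
\begin{proof}
The inequality $\re\langle fv,sv\rangle\ge\delta\|v\|^2$ shows that $s$ is bounded below. Since $s$ is Hermitian, it is invertible. For real $t$ put $F_t=f-itI$. Then $\re(sF_t)=\re(sf)>0$, so $F_t$ is invertible, and
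\[
\re(sF_t^{-1})=(F_t^{-1})^*\re(sf)F_t^{-1}>0 .
\]
Now use the formula $2\varepsilon(f)-I=\lim_{R\to\infty}\frac1\pi\int_{-R}^RF_t^{-1}\,dt$.
\end{proof}

Note that $\varepsilon(f)$ depends continuously on $f$, and that $\varepsilon(2e-I)=e$ for an idempotent $e$. If (R) holds and $f$ is a matrix over $\cA$, then so is $\varepsilon(f)$, by Lemma \ref{lem:inverse}(1).

From now on $\Sigma$ is a compact metric space and $\Sigma_0$ is a closed, possibly empty, subset. All maps on these spaces are continuous, and relations between maps are meant pointwise. We use freely that a map from $\Sigma_0$ to a Banach space extends to $\Sigma$ (Dugundji's theorem).

\begin{lem}\label{lem:select}
Let $\cR=\cA$ or $\cR=\cB$, and let $s\colon\Sigma\to\GL_n(\cB)$ be Hermitian. If $\cR=\cA$, assume that {\rm(R)} holds and that the values of $s$ are pluriharmonic. Then every map $e\colon\Sigma_0\to\Idem_n(\cR)$ adapted to $s$ extends to a map $\Sigma\to\Idem_n(\cR)$ adapted to $s$.
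\end{lem}
\begin{proof}
The inequality $\re(s(\sigma)f)>0$ is convex in $f\in\cR^{n\times n}$ and open in $(\sigma,f)$. It has a solution for each $\sigma$, by (R) if $\cR=\cA$ and with $f=s(\sigma)$ if $\cR=\cB$. An extension of $2e-I$ to a map $\Sigma\to\cR^{n\times n}$ solves it near $\Sigma_0$. Using a partition of unity, patch this extension with constant solutions on open sets disjoint from $\Sigma_0$. We get a solution $f$ on $\Sigma$ with $f=2e-I$ on $\Sigma_0$, and $\varepsilon(f)$ is the required map.
\end{proof}

\begin{lem}\label{lem:linearize}
The matrices $\beta^*D^{-1}\beta$, where $\beta$ is a scalar matrix with $k$ columns and $D$ is Hermitian, pluriharmonic, and invertible, are dense among the Hermitian elements of $\cB^{k\times k}$.
\end{lem}
\begin{proof}
Direct sums of the $D$'s show that these matrices are closed under addition. Sums of products $w=c_1\cdots c_r$ of pluriharmonic $k\times k$ matrices are dense in $\cB^{k\times k}$, so it suffices to represent $w+w^*$. Let $\Lambda$ be the block matrix with $r+1$ identities on the diagonal, $-c_1,\dots,-c_r$ just above it, and zeros elsewhere. The upper right block of $\Lambda^{-1}$ is $w$, so $w=\gamma_1^*\Lambda^{-1}\gamma_2$ with scalar $\gamma_1,\gamma_2$. Take
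\[
D=\begin{bmatrix}0&\Lambda^*\\ \Lambda&0\end{bmatrix},\qquad \beta=\begin{bmatrix}\gamma_1\\ \gamma_2\end{bmatrix}.\qedhere
\]
\end{proof}

\subsection{Deformation of families of idempotents}

\begin{prop}\label{prop:deform}
Assume {\rm(R)}, and let $e\colon\Sigma\to\Idem_k(\cB)$ map $\Sigma_0$ into $\Idem_k(\cA)$.
\begin{enumerate}
\item There are $m\ge1$ and $p\in\Idem_m(\cA)$ such that $e\oplus p$ is homotopic, relative to $\Sigma_0$, to a map into $\Idem_{k+m}(\cA)$.
\item If {\rm(L)} also holds, then $e$ is homotopic, relative to $\Sigma_0$, to a map into $\Idem_k(\cA)$.
\end{enumerate}
\end{prop}
\begin{proof}
Extend $e|_{\Sigma_0}$ to a map $a\colon\Sigma\to\cA^{k\times k}$, and put $h=a+a^*-I$. The Hermitian map $h-(e+e^*-I)$ vanishes on $\Sigma_0$. By a partition of unity and Lemma \ref{lem:linearize}, it is a uniform limit of finite sums $\sum_j\chi_j\beta_j^*D_j^{-1}\beta_j$, where the functions $\chi_j\ge0$ vanish on $\Sigma_0$. Such a sum equals $\beta^*D^{-1}\beta$ with $D=\bigoplus_jD_j$ and $\beta=\col[\sqrt{\chi_j}\,\beta_j]$. Since $e$ is adapted to $e+e^*-I$, we can choose the approximation so close that $e$ is adapted to
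\[
s:=h-\beta^*D^{-1}\beta .
\]
Thus $s$ is invertible, and so is the pluriharmonic matrix
\begin{equation}\label{eq:L}
L:=\begin{bmatrix}h&\beta^*\\ \beta&D\end{bmatrix}=T_1^*(s\oplus D)T_1,\qquad\text{where } T_t=\begin{bmatrix}I&0\\tD^{-1}\beta&I\end{bmatrix}.
\end{equation}
Let $m$ be the size of $D$. By Lemma \ref{lem:select} there is $p\in\Idem_m(\cA)$ adapted to $D$. On $\Sigma_0$ we have $\beta=0$ and $L=s\oplus D$. So the same lemma gives a map $E\colon\Sigma\to\Idem_{k+m}(\cA)$ that is adapted to $L$ and equals $e\oplus p$ on $\Sigma_0$.

(1) Apply Lemma \ref{lem:select}, with $\cR=\cB$, to $T_t^*(s\oplus D)T_t$ on $\Sigma\times[0,1]$. Prescribe the idempotent to be $E$ for $t=1$, and to be $e\oplus p$ for $t=0$ and on $\Sigma_0\times[0,1]$. The extension is the required homotopy.

(2) We deform the inclusion $\iota=\col[0,I_m]$ until it intertwines $p$ and $E$, and then pass to the quotient. For $0\le t\le1$ put
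\[
\iota_t=(E+t(I-E))\,\iota\,p+((I-E)+tE)\,\iota\,(I-p).
\]
These are matrices over $\cA$, with $\iota_1=\iota$ and $E\iota_0=\iota_0p$. On $\Sigma_0$ we have $\iota_t=\iota$ for all $t$.

We claim that $p$ is adapted to $\iota_t^*L\iota_t$. Fix a point of $\Sigma$ and $v\in\ran p$. Put $x=E\iota v$ and $y=(I-E)\iota v$, so that $\iota_tv=x+ty$. The quadratic polynomial $q(t)=\langle L(x+ty),x+ty\rangle$ is concave, because $\langle Ly,y\rangle\le0$. With positive constants $\delta$ and $c$ independent of $v$, we have
\[
\delta\|v\|^2\le\langle Dv,v\rangle=q(1)\le\|L\|\bigl(\|x\|^2+2\|x\|\|y\|\bigr)\le c\|x\|\|v\|
\]
and $q(0)\ge\delta\|x\|^2$. Hence $q(0)$ and $q(1)$ are bounded below by a positive multiple of $\|v\|^2$. By concavity so is $q(t)$ for $0\le t\le1$. The argument on $\ker p$ is the same with the signs reversed. This proves the claim.

It follows that $\iota_t^*L\iota_t$ is invertible. So $\iota_t$ is left invertible over $\cB$, and by Lemma \ref{lem:inverse}(2) it is left invertible over $\cA$. The inequality $\|I-\mu\iota_t\|<1$ is open, and convex in $\mu$, so a partition of unity gives a continuous solution $\mu_t$ over $\cA$ on $\Sigma\times[0,1]$. Then $\lambda_t=(\mu_t\iota_t)^{-1}\mu_t$ is a continuous left inverse of $\iota_t$ over $\cA$. Choose $N$ so that $\|(\iota_t-\iota_{t'})\lambda_{t'}\|<1$ on $\Sigma$ whenever $|t-t'|\le1/N$. Put $G_1=I$ and, successively for $j=N,\dots,1$,
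\[
G_t=\bigl(I+(\iota_t-\iota_{j/N})\lambda_{j/N}\bigr)G_{j/N},\qquad (j-1)/N\le t\le j/N .
\]
Then $G_t\in\GL_{k+m}(\cA)$ and $G_t\iota=\iota_t$, and $G_t=I$ on $\Sigma_0$.

The invertible Hermitian matrix $L_t=G_t^*LG_t$ has the invertible lower right block $\iota_t^*L\iota_t$. Let $s_t\in\GL_k(\cB)$ be the Schur complement of this block, so that $s_t^{-1}$ is the upper left block of $L_t^{-1}$. Then $s_1=s$, and $s_t=s$ on $\Sigma_0$.

The idempotent $E'=G_0^{-1}EG_0$ is adapted to $L_0$, and $E'\iota=\iota p$. Therefore
\[
E'=\begin{bmatrix}e'&0\\ *&p\end{bmatrix},\qquad e'\colon\Sigma\to\Idem_k(\cA),
\]
and $e'=e$ on $\Sigma_0$. Multiplying $\re(L_0(2E'-I))>0$ on both sides by $L_0^{-1}$ gives $\re((2E'-I)L_0^{-1})>0$. The upper left block of this inequality is $\re((2e'-I)s_0^{-1})>0$. Multiplying on both sides by $s_0$, we see that $e'$ is adapted to $s_0$.

Finally, apply Lemma \ref{lem:select}, with $\cR=\cB$, to $s_t$ on $\Sigma\times[0,1]$. Prescribe the idempotent to be $e'$ for $t=0$, and to be $e$ for $t=1$ and on $\Sigma_0\times[0,1]$. The extension is a homotopy between $e$ and $e'$ relative to $\Sigma_0$.
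\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
We use the standard facts on the K-theory of Banach algebras from \cite[Sections 4--8]{Bla}. Assume (R). Proposition \ref{prop:deform}(1), with $\Sigma$ a point, shows that $K_0(\cA)\to K_0(\cB)$ is onto. Suppose that two idempotents over $\cA$ have the same class in $K_0(\cB)$. After we add an identity matrix to both and pad them with zeros, they are joined by a path of idempotents over $\cB$. Proposition \ref{prop:deform}(1), with $\Sigma=[0,1]$ and $\Sigma_0=\{0,1\}$, shows that they have the same class in $K_0(\cA)$.

The pair $(C(\mathbb{T},\cA),C(\mathbb{T},\cB))$ also satisfies (R), by a partition of unity. Since $K_0(C(\mathbb{T},\cR))\cong K_0(\cR)\oplus K_1(\cR)$ naturally in $\cR$, the statement about $K_1$ follows.

Now assume (R) and (L). Apply Proposition \ref{prop:deform}(2) to a ball of any dimension $j\ge0$ and its boundary. It shows that $\Idem_k(\cA)\subseteq\Idem_k(\cB)$ is a weak homotopy equivalence for every $k$.

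To pass to invertible matrices, fix $k$, and for $n\ge k$ put
\[
{\rm St}_n(\cR)=\{(u,w)\in\cR^{n\times k}\times\cR^{k\times n}\colon wu=I_k\}.
\]
The map $(u,w)\mapsto uw$ into $\Idem_n(\cR)$ is $\GL_n(\cR)$-equivariant. It is locally trivial, because $e'e+(I-e')(I-e)$ conjugates an idempotent $e$ to any nearby idempotent $e'$. Its fibre over $I_k\oplus0$ is $\GL_k(\cR)$. The inclusion ${\rm St}_n(\cR)\subseteq{\rm St}_{n+k}(\cR)$ is homotopic to a constant map, through
\[
\bigl(\col[u\cos\theta,\,I_k\sin\theta],\ [w\cos\theta\ \ I_k\sin\theta]\bigr),\qquad 0\le\theta\le\pi/2 .
\]
The homotopy exact sequences therefore give bijections
\[
\varinjlim_n\pi_{j+1}\bigl(\Idem_n(\cR),I_k\oplus0\bigr)\cong\pi_j\bigl(\GL_k(\cR),I_k\bigr),\qquad j\ge0,
\]
which are natural in $\cR$. Hence the inclusion of topological groups $\GL_k(\cA)\subseteq\GL_k(\cB)$ is a weak homotopy equivalence.
\end{proof}

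\section{Operator algebras and their $C^*$-covers}\label{sec:opalg}

\subsection{Hereditary pairs}

\begin{prop}\label{prop:hereditary}
Let $(\cA,\cB)$ be a hereditary pair, let $L\in\GL_n(\cB)$ be pluriharmonic, and put $\kappa=\|L\|\|L^{-1}\|$. Then
\[
\inf\{\|I-Lf\|\colon f\in\cA^{n\times n}\}\le\sqrt{1-\kappa^{-2}}.
\]
In particular, {\rm(R)} holds.
\end{prop}
\begin{proof}
By the Hahn--Banach theorem it suffices to bound $|\phi(I)|$, where $\phi$ is a functional of norm one on $\cB^{n\times n}$ that vanishes on $L\cA^{n\times n}$. By polar decomposition and the GNS construction, $\phi=\langle\pi(\cdot)v,y\rangle$. Here $\pi$ is a unital $*$-representation of $\cB$ on a Hilbert space $H$, applied entrywise, and $v,y\in H^n$ are unit vectors.

Let $M$ be the closed span of $\pi(\cA)v_1,\dots,\pi(\cA)v_n$. The closure of $\pi(\cA^{n\times n})v$ is $M^n$. So $v\in M^n$ and $y\perp\pi(L)M^n$. Since $L$ is pluriharmonic, the compression of $\pi(L)$ to $M^n$ is $\pi_M(L)$. Put $z=\pi_M(L^{-1})v\in M^n$. Then
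\[
\langle\pi(L)z,v\rangle=1,\qquad\|\pi(L)z\|\le\kappa,\qquad y\perp\pi(L)z .
\]
Bessel's inequality gives $|\langle v,y\rangle|^2+\kappa^{-2}\le1$, and $\phi(I)=\langle v,y\rangle$.
\end{proof}

\begin{cor}\label{cor:twosided}
If $(\cA,\cB)$ and $(\cA^*,\cB)$ are both hereditary, then $(\cA,\cB)$ is an Oka pair.
\end{cor}
\begin{proof}
Taking adjoints shows that (R) for $\cA^*$ is the same as (L) for $\cA$. Apply Proposition \ref{prop:hereditary} and Theorem \ref{thm:abstract}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opalg}]
Part (2) follows from Proposition \ref{prop:hereditary} and Theorem \ref{thm:abstract}. For (1), let $\pi$ be a unital $*$-representation of $C^*_{\max}(\cA)$, and let $M\neq 0$ be invariant under $\pi(\cA)$ or under $\pi(\cA^*)$. In either case $a\mapsto P_M\pi(a)|_M$ is a unital completely contractive homomorphism on $\cA$. Its extension to $C^*_{\max}(\cA)$ is the required $\pi_M$, so Corollary \ref{cor:twosided} applies.
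\end{proof}

\subsection{Applications}\label{sec:appl}
Information can be carried from either algebra of a pair to the other. We first compute the K-groups of some universal $C^*$-algebras from their analytic parts.

\begin{cor}\label{cor:comm}
Let $Q$ be a matrix polynomial in $d$ commuting variables, and assume that $Z=\{z\in\overline{\mathbb{D}}{}^d\colon\|Q(z)\|\le1\}$ is nonempty. Let $\cB$ be the universal unital $C^*$-algebra generated by commuting contractions $x_1,\dots,x_d$, not assumed normal, with $\|Q(x)\|\le1$. Then the quotient map $\cB\to C(Z)$ is an isomorphism on K-theory. If $Z$ is connected, then $\cB$ has no projections other than $0$ and $1$.
\end{cor}
\begin{proof}
Let $\cA$ be the closed unital algebra generated by the $x_j$. The relations are preserved by compression to invariant and to coinvariant subspaces, so $(\cA,\cB)$ is an Oka pair by Corollary \ref{cor:twosided}. Characters of $\cA$ are completely contractive, so its maximal ideal space is $Z$. The Gelfand transform $\cA\to C(Z)$ is an isomorphism on K-theory \cite{No,T3}, and it factors through $\cB$. If $Z$ is connected, then the only idempotents of $\cA$ are $0$ and $1$. These are isolated points of $\Idem_1(\cB)$, so they are all of its points.
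\end{proof}

\begin{cor}\label{cor:graded}
Let $(\cA,\cB)$ be a hereditary pair, and let $\gamma$ be a continuous action of the circle on $\cB$ by $*$-automorphisms. Assume that $\cA$ is the closed span of the spaces $\cA_n=\{a\in\cA\colon\gamma_z(a)=z^na\text{ for all }z\}$, $n\ge0$. Then the inclusion $\cA_0\subseteq\cB$ is an isomorphism on K-theory.
\end{cor}
\begin{proof}
For $0\le r<1$, the Poisson integral of $\gamma$ is a contractive map on $\cA$ that multiplies $\cA_n$ by $r^n$. It is therefore a homomorphism. These maps form a homotopy between a retraction onto $\cA_0$ and the identity of $\cA$. Apply Theorem \ref{thm:opalg}(2).
\end{proof}

\begin{ex}
Let $P$ be a monoid with a homomorphism $\ell\colon P\to(\mathbb{Z}_+,+)$ that vanishes only at the identity. Let $\cB$ be the universal $C^*$-algebra for representations of $P$ by isometries, and let $\cA$ be the closed span of these isometries. An isometry remains one on an invariant subspace, so the pair is hereditary. The function $\ell$ defines a circle action with $\cA_0=\C$. Hence $K_0(\cB)=\mathbb{Z}$ and $K_1(\cB)=0$, whatever the relations in $P$ are. This covers any number of commuting isometries, and all Artin monoids.
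\end{ex}

\begin{ex}
The Toeplitz--Pimsner algebra of a unital $C^*$-correspondence over $\mathcal{D}$ is universal for bimodule maps $t$ with $t(\xi)^*t(\eta)=\langle\xi,\eta\rangle$. These relations pass to subspaces invariant under $\mathcal{D}$ and all $t(\xi)$. So Corollary \ref{cor:graded} shows that this algebra has the K-groups of $\mathcal{D}$, which is a theorem of Pimsner \cite{Pi}.

The simplest case shows that (L) cannot be dropped from the second part of Theorem \ref{thm:abstract}. The disc algebra and the Toeplitz algebra form a hereditary pair. It is not an Oka pair, since only the second algebra has nontrivial idempotents.
\end{ex}

In the opposite direction, a deformation that is not analytic yields analytic conclusions.

\begin{ex}
Let $R>1$, and let $\cB$ be the universal $C^*$-algebra generated by invertible elements $x_1,\dots,x_d$ with $\|x_j^{\pm1}\|\le R$. Let $\cA$ be the closed algebra generated by the $x_j^{\pm1}$. Corollary \ref{cor:twosided} applies. The $*$-homomorphisms $x_j\mapsto x_j|x_j|^{-t}$, $0\le t\le1$, retract $\cB$ onto the full $C^*$-algebra $C^*(\mathbb{F}_d)$ of the free group. So restriction to unitaries, $\cA\to C^*(\mathbb{F}_d)$, gives a bijection between the isomorphism classes of finitely generated projective modules, and a weak homotopy equivalence on every $\GL_k$.
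\end{ex}

\section{Pseudoconvex nc domains and the distance to nc functions}\label{sec:psc}

Let $\Gamma$ be an nc set and $X\in\Gamma_n$. A subspace $M\subseteq\C^n$ is a \emph{kernel for $X$ in $\Gamma$} if $M=\ker T$ for some $T\colon X\to Y$ with $Y\in\Gamma$. It is \emph{split} if it is the range of an idempotent that commutes with $X$. Split subspaces are kernels, and kernels are invariant under $X$. The graph of an intertwiner $X\to Y$ is split for $X\oplus Y$.

\subsection{Analytic discs attached to unitary orbits}
Let $M$ be invariant under $X$, let $P$ be the orthogonal projection onto $M$, and let $P^\perp=I-P$. Put
\begin{equation}\label{eq:disc}
X(\zeta)=X+(\zeta-1)PXP^\perp,\qquad\zeta\in\C .
\end{equation}
Thus the upper right corner of the block triangular tuple $X$ is multiplied by $\zeta$. For $|\zeta|=1$ we have $X(\zeta)=U_\zeta XU_\zeta^*$, where $U_\zeta=\zeta P+P^\perp$.

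\begin{prop}\label{prop:disc}
Let $\Omega$ be a pseudoconvex nc domain, let $X\in\Omega$, and let $M$ be a kernel for $X$ in $\Omega$. Then $X(\zeta)\in\Omega$ for $|\zeta|\le1$. If $M\ne0$ and $W$ is an isometry with range $M$, then $W^*XW\in\Omega$.
\end{prop}
\begin{proof}
The second statement follows from the first, because $W^*XW$ is unitarily similar to a direct summand of $X(0)$.

Let $X\in\Omega_n$, and let $\psi$ be a continuous plurisubharmonic exhaustion function of $\Omega_n$ \cite[Theorem 2.6.7]{Ho}. Taking the maximum over unitary orbits, we may assume that $\psi$ is unitarily invariant. Let $\Delta$ be the compact set $\{\psi\le\psi(X)\}$.

We shall use the following continuity principle. Let $\varphi_\tau$ be a continuous family of entire maps $\C\to(\C^{n\times n})^d$, indexed by an interval. Suppose that every $\varphi_\tau$ sends the unit circle into $\Delta$, and that one of them sends the closed unit disc into $\Delta$. Then they all send the closed disc into $\Delta$. Indeed, the condition $\varphi_\tau(\overline{\mathbb{D}})\subseteq\Omega_n$ is open in $\tau$, and by the maximum principle it is equivalent to the closed condition $\varphi_\tau(\overline{\mathbb{D}})\subseteq\Delta$. The same holds for the strip $0\le\re z\le1$ and its boundary, provided that $\varphi_\tau(z)$ is always unitarily similar to $\varphi_\tau(\re z)$. In that case $\psi\circ\varphi_\tau$ is a convex function of $\re z$.

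Suppose first that $M=\ran E$ for an idempotent $E$ commuting with $X$. We show that the disc \eqref{eq:disc} lies in $\Delta$. The invertible matrices $J_\theta=E+e^{i\theta}(I-E)$, $0\le\theta\le\pi$, commute with $X$. Hence $|J_\theta|X|J_\theta|^{-1}$ is unitarily similar to $X$. We apply the continuity principle to the maps $z\mapsto|J_\theta|^zX|J_\theta|^{-z}$, of which the one with $\theta=0$ is constant. With $J=J_\pi=2E-I$ we obtain
\[
X^\tau:=|J|^\tau X|J|^{-\tau}\in\Delta,\qquad0\le\tau\le1 .
\]
Write $J=U|J|$ with $U$ unitary. Since $J=J^{-1}=U^*(U|J|^{-1}U^*)$, uniqueness of the polar decomposition gives $U=U^*$ and $|J|=U|J|^{-1}U$. Therefore $|J|^{1/2}J|J|^{-1/2}=U$. So $U$ commutes with $X^{1/2}$, and its eigenspace $|J|^{1/2}M$ reduces $X^{1/2}$.

Now form the discs \eqref{eq:disc} for $X^\tau$ and its invariant subspace $|J|^\tau M$, $0\le\tau\le1/2$. Their boundaries lie in $\Delta$, and the disc with $\tau=1/2$ is constant. By the continuity principle the disc with $\tau=0$ lies in $\Delta$.

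In general $M=\ker T$, where $T\colon X\to Y$ and $Y\in\Omega$. For $t>0$ the graph of $tT$ is split for $X\oplus Y$. By the case just treated, the corresponding discs lie in a compact subset of $\Omega$ that does not depend on $t$. The singular value decomposition of $T$ shows that the projections onto these graphs converge to $P\oplus P_{\ran T}$ as $t\to\infty$. So the disc for $X\oplus Y$ and $M\oplus\ran T$ lies in $\Omega$, and its first direct summand is $X(\zeta)$.
\end{proof}

\subsection{A distance formula}
The next result is our source of nc functions. It holds on an arbitrary nc set.

\begin{prop}\label{prop:dist}
Let $g$ and $w$ be functions on an nc set $\Gamma$, with values in $\C^{k\times k}$, that respect direct sums. Assume that every $w(X)$ is invertible, and let $r\ge0$. Suppose that
\begin{equation}\label{eq:dist}
\dist\bigl(g(X)v,\;w(X)(M\otimes\C^k)\bigr)\le r\|v\|
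\end{equation}
for every $X\in\Gamma$, every kernel $M$ for $X$ in $\Gamma$, and every $v\in M\otimes\C^k$. Then there is an nc function $f$ on $\Gamma$ with $\|g-wf\|_\Gamma\le r$.
\end{prop}
\begin{proof}
Let $i=(X^i,v_i)$ run over all couples with $X^i\in\Gamma_n$ and $v_i\in\C^n\otimes\C^k$, $n\ge1$. Define compact sets
\[
B_i=\{z\in\C^n\otimes\C^k\colon\|g(X^i)v_i-w(X^i)z\|\le r\|v_i\|\}.
\]
For a nonempty finite set $F$ of indices, put $X^F=\bigoplus_{i\in F}X^i$ and $v_F=\bigoplus_{i\in F}v_i$. Let $M_F$ be the intersection of the kernels of all intertwiners $T$ from $X^F$ to points of $\Gamma$ such that $Tv_F=0$. Finitely many such $T$ suffice, and they can be stacked in a column. So $M_F$ is itself a kernel.

We claim that $M_F\otimes\C^k$ meets $\prod_{i\in F}B_i$. If not, the subspace $w(X^F)(M_F\otimes\C^k)$ misses the product of the balls with centres $g(X^i)v_i$ and radii $r\|v_i\|$. By separation there is $y=\bigoplus y_i$, orthogonal to this subspace, such that
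\begin{equation}\label{eq:sep}
|\langle g(X^F)v_F,y\rangle|>r\sum_{i\in F}\|v_i\|\|y_i\| .
\end{equation}
For $\epsilon>0$ let $S=\bigoplus t_iI$, where $t_i>0$ and $t_i^2=(\|y_i\|+\epsilon)/(\|v_i\|+\epsilon)$. The matrix $S$ commutes with $X^F$, $g(X^F)$, and $w(X^F)$. Hence $SM_F$ is a kernel, $Sv_F\in SM_F\otimes\C^k$, and $S^{-1}y\perp w(X^F)(SM_F\otimes\C^k)$. By \eqref{eq:dist},
\[
|\langle g(X^F)v_F,y\rangle|=|\langle g(X^F)Sv_F,S^{-1}y\rangle|\le r\|Sv_F\|\|S^{-1}y\|\le r\sum_{i\in F}(\|v_i\|+\epsilon)(\|y_i\|+\epsilon).
\]
Letting $\epsilon\to0$ contradicts \eqref{eq:sep}. This proves the claim.

Thus the closed sets $\{z\in\prod_iB_i\colon\bigoplus_{i\in F}z_i\in M_F\otimes\C^k\}$ are nonempty. They decrease as $F$ grows, since an intertwiner can be extended by zero. By Tychonoff's theorem they have a common point $z$. For finitely many intertwiners $T_i\colon X^i\to Y$ with $Y\in\Gamma$, we then have
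\[
\textstyle\sum_iT_iv_i=0\quad\Longrightarrow\quad\sum_iT_iz_i=0 .
\]
Define $f(X^i)v_i=z_i$. The implication, with scalar $T_i$, shows that each $f(X)$ is linear. Applied to the couples $(X,v)$ and $(Y,Tv)$, where $T\colon X\to Y$, it shows that $f$ respects intertwinings. The estimate holds because $z_i\in B_i$.
\end{proof}

\section{Analytic vs.\ continuous nc functions}\label{sec:oka}

\begin{prop}\label{prop:WD}
Let $\Omega$ be a pseudoconvex nc domain, and let $L=a+b^*$ with $a,b\in H^\infty(\Omega)^{k\times k}$. Assume that every $L(X)$ is invertible and that $\kappa=\|L\|_\Omega\|L^{-1}\|_\Omega<\infty$. Then there is $f\in H^\infty(\Omega)^{k\times k}$ with
\[
\|I-Lf\|_\Omega\le\sqrt{1-\kappa^{-2}},\qquad\|f\|_\Omega\le2\|L^{-1}\|_\Omega .
\]
The same is true with $fL$ in place of $Lf$.
\end{prop}
\begin{proof}
Let $M$ be a kernel for $X$ in $\Omega$, let $v\in M\otimes\C^k$ be a unit vector, and let $W$ be an isometry with range $M$. By Proposition \ref{prop:disc}, the point $X'=W^*XW$ belongs to $\Omega$. Since $W\colon X'\to X$, we have $W^*a(X)W=a(X')$, and likewise for $b$. So $W^*L(X)W=L(X')$.

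The vector $z=WL(X')^{-1}W^*v$ lies in $M\otimes\C^k$. It satisfies $\langle L(X)z,v\rangle=1$ and $\|L(X)z\|\le\kappa$. So the distance from $v$ to the line spanned by $L(X)z$ is at most $\sqrt{1-\kappa^{-2}}$. Proposition \ref{prop:dist}, with $g=I$ and $w=L$, gives $f$. Its bound follows from $\|Lf\|_\Omega\le2$.

For the last statement, apply this result on the pseudoconvex nc domain $\Omega^\top=\{X^\top\colon X\in\Omega\}$. The operation $g^\top(X)=g(X^\top)^\top$ preserves norms, adjoints, and nc functions, and it reverses products.
\end{proof}

It remains to identify the continuous side. The following is a Weierstrass theorem for nc $*$-functions.

\begin{lem}\label{lem:weier}
Let $\Gamma$ be a bounded, unitarily invariant nc set. Then $\cC(\Gamma)$ is the $C^*$-algebra generated by $1$ and the coordinate functions.
\end{lem}
\begin{proof}
Polynomials in $x$ and $x^*$ are uniformly continuous on $\Gamma$, and so are their uniform limits. Conversely, let $g\in\cC(\Gamma)$ have the modulus of continuity $\omega$, and let $\|X\|\le R$ on $\Gamma$. Let $\mathcal{P}$ be the space of functions on $\Gamma$ given by polynomials in $x,x^*$ of degree less than $m$. We show that some $q\in\mathcal{P}$ satisfies $\|g-q\|_\Gamma\le\frac12\omega(2\pi R/m)$.

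Since $\mathcal{P}$ is finite-dimensional and $\Gamma$ is closed under direct sums, evaluation at a suitable point is injective on $\mathcal{P}$. So, by compactness and direct sums, it suffices to obtain the estimate at a single point $X\in\Gamma_n$. Put $Y=X^{(n)}$. By trace duality there are unit vectors $v,y\in\C^{n^2}$ with
\[
y\perp\mathcal{P}(Y)v,\qquad\dist(g(X),\mathcal{P}(X))=|\langle g(Y)v,y\rangle|,
\]
unless this distance is zero.

For $0\le j<m$, let $M_j$ be spanned by the words of length at most $j$ in $Y$ and $Y^*$, applied to $v$. Let $M_{-1}=0$ and $M_m=\C^{n^2}$. Let $U_\theta$ be multiplication by $e^{ij\theta}$ on $M_j\ominus M_{j-1}$. The tuple $Y$ is block tridiagonal in this decomposition, so $U_\theta YU_\theta^*=e^{i\theta}Y^++Y^0+e^{-i\theta}Y^-$. As Fourier coefficients, $Y^\pm$ have norm at most $R$. Hence $\|U_\theta YU_\theta^*-Y\|\le2R|\theta|$.

For $\theta=\pi/m$ we have $U_\theta v=v$ and $U_\theta y=-y$. Therefore
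\[
2|\langle g(Y)v,y\rangle|=|\langle(g(Y)-g(U_\theta YU_\theta^*))v,y\rangle|\le\omega(2\pi R/m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
By Proposition \ref{prop:WD}, the pair $(H^\infty(\Omega),C^*(\Omega))$ satisfies (R) and (L), so Theorem \ref{thm:abstract} applies. If $\Omega$ is bounded, then the coordinate functions belong to $H^\infty(\Omega)$, and Lemma \ref{lem:weier} gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
A bounded nc function $f$ on $\Gamma^\epsilon$ is analytic on every level. The Schwarz lemma on complex lines gives
\begin{equation}\label{eq:lip}
\|f(X')-f(X)\|\le2\epsilon^{-1}\|f\|_{\Gamma^\epsilon}\|X'-X\|,\qquad X\in\Gamma,\ \|X'-X\|<\epsilon .
\end{equation}
So $\cA(\Gamma)\subseteq\cC(\Gamma)$, and by Lemma \ref{lem:weier} these two algebras form a pair.

Let $L$ be an invertible pluriharmonic matrix for this pair, and fix $c>\max\{\|L\|_\Gamma,\|L^{-1}\|_\Gamma\}$. Given $\eta>0$, choose $L'=a+b^*$ with $\|L-L'\|_\Gamma<\eta$, where $a$ and $b$ are bounded nc functions on some $\Gamma^\epsilon$. If $\eta$ is small, then $L'$ and its inverse have norm less than $c$ on $\Gamma$. By \eqref{eq:lip}, these bounds persist on some $\Gamma^{\epsilon'}$ with $0<\epsilon'<\epsilon$.

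Choose a pseudoconvex nc domain $\Omega$ with $\Gamma^\delta\subseteq\Omega\subseteq\Gamma^{\epsilon'}$, and apply Proposition \ref{prop:WD} to $L'$ on $\Omega$. The resulting $f$ is a matrix over $\cA(\Gamma)$, and
\[
\|I-Lf\|_\Gamma\le\sqrt{1-c^{-4}}+2c\eta .
\]
This is less than $1$ for small $\eta$, which proves (R). The proof of (L) is the same, and Theorem \ref{thm:abstract} applies.
\end{proof}

Pseudoconvexity cannot be left out of Theorem \ref{thm:domain}.

\begin{ex}
Let $x=\col[x_1,x_2]$, and let $\Omega$ be the nc domain in $(\C^2)_{\rm nc}$ on which $\frac14I<x^*x<I$. The idempotent $x(x^*x)^{-1}x^*$ belongs to $C^*(\Omega)^{2\times2}$. On a sphere in $\Omega_1$ it is the Hopf map into the space of rank one idempotents, which retracts onto $S^2$. By Hartogs' theorem, an analytic idempotent on the shell $\Omega_1$ extends to the ball, and so it is null-homotopic on the sphere. Thus $(H^\infty(\Omega),C^*(\Omega))$ is not an Oka pair.
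\end{ex}

\section{The nc Cauchy--Riemann equation}\label{sec:dbar}

\begin{proof}[Proof of Theorem \ref{thm:dbar}]
On each level $\Omega_n$ the equation $\bar\partial g=\alpha$ has a smooth solution \cite[Corollary 4.2.6]{Ho}. By averaging we may assume that $g(UXU^*)=Ug(X)U^*$ for all unitary $U$. We fix such a $g$ on every level. It need not be bounded or respect direct sums.

\emph{Step 1: the corners of a solution are determined by $\alpha$.}
Let $M$ be a kernel for $X$ in $\Omega$, with projection $P$. By Proposition \ref{prop:disc} we can define
\[
H(X,M)=\frac1\pi\int_{|\zeta|<1}P^\perp\,\alpha(X(\zeta))(PXP^\perp)\,P\;dA(\zeta),
\]
where $dA$ is area measure. Since $PXP^\perp=\frac12(X(1)-X(-1))$, we have $\|H(X,M)\|\le C$. Also $H(X,M)=0$ if $M$ reduces $X$. The function $H$ respects unitary similarities, and
\begin{equation}\label{eq:Hsum}
H(X\oplus Y,M\oplus0)=H(X,M)\oplus0,\qquad Y\in\Omega .
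\end{equation}
The function $\gamma(\zeta)=P^\perp g(X(\zeta))P$ equals $\zeta^{-1}\gamma(1)$ on the unit circle, by equivariance. Hence Stokes' formula gives
\begin{equation}\label{eq:corner}
P^\perp g(X)P=\frac1{2\pi i}\oint_{|\zeta|=1}\gamma\,d\zeta=\frac1\pi\int_{|\zeta|<1}\partial_{\bar\zeta}\gamma\,dA=H(X,M).
\end{equation}

\emph{Step 2: a bounded solution at one point.}
For $X\in\Omega_n$, let $\cG(X)$ be the compact set of all $G\in\C^{n\times n}$ such that $\|G\|\le C$ and $P_M^\perp GP_M=H(X,M)$ for every split $M$. We show that $\cG(X)$ is nonempty.

By equivariance, $g(X^{(m)})=G_m^{(m)}$ for some $G_m\in\C^{n\times n}$. Let $m\ge2$. By \eqref{eq:Hsum} and \eqref{eq:corner}, the matrix $(G_m-G_2)^{(2)}$ leaves invariant every split subspace for $X^{(2)}$. In particular it leaves invariant the graph of every $T\colon X\to X$, so $G_m-G_2$ commutes with every such $T$. Consequently $(G_m-G_2)^{(m)}$ leaves invariant the kernel $M$ of every intertwiner $X^{(m)}\to X^{(l)}$. For such $M$ we get
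\[
\|P_M^\perp G_2^{(m)}P_M\|=\|H(X^{(m)},M)\|\le C.
\]

Apply Proposition \ref{prop:dist} on the nc set $\{X^{(m)}\colon m\ge2\}$ to the function $X^{(m)}\mapsto G_2^{(m)}$, with $w=I$ and $r=C$. The resulting nc function has the value $F^{(2)}$ at $X^{(2)}$, where $F$ commutes with every $T\colon X\to X$ and $\|G_2-F\|\le C$. In particular $F$ leaves every split subspace invariant. By \eqref{eq:Hsum} and \eqref{eq:corner}, $G_2-F\in\cG(X)$.

\emph{Step 3: a compatible choice at all points.}
Let $X=X^1\oplus\dots\oplus X^l$, where the $X^i\in\Omega$ are distinct, and let $G\in\cG(X)$. Since $H$ vanishes on reducing subspaces, $G$ commutes with every orthogonal projection that commutes with $X$. These projections span the $*$-algebra of all $T$ such that $T$ and $T^*$ commute with $X$. So $G$ commutes with this algebra.

It follows that $G=G^1\oplus\dots\oplus G^l$, and $G^i\in\cG(X^i)$ by \eqref{eq:Hsum}. It also follows that $WG^i=G^jW$ whenever $W\colon X^i\to X^j$ and $W^*\colon X^j\to X^i$.Thus any finite number of the conditions defining an nc $*$-function can be satisfied in $\prod_{X\in\Omega}\cG(X)$. By Tychonoff's theorem there is an nc $*$-function $u$ with $u(X)\in\cG(X)$ for all $X$. In particular $\|u\|_\Omega\le C$.

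\emph{Step 4: regularity.}
Fix $X\in\Omega_n$ and a direction $Z$. For a small fixed $\epsilon>0$ and all small $t\in\C$, the points
\[
Y^t=\begin{bmatrix}X+tZ&\epsilon Z\\0&X\end{bmatrix},\qquad V^t=(X+tZ)\oplus X\oplus Y^t
\]
belong to $\Omega$. By equivariance, $g(V^t)=g_1(t)\oplus g_2(t)\oplus g_3(t)$. The $g_i$ are smooth, with $\partial_{\bar t}g_1(0)=\alpha(X)(Z)$ and $\partial_{\bar t}g_2=0$.

By \eqref{eq:corner}, the matrix $u(V^t)-g(V^t)=h_1\oplus h_2\oplus h_3$ leaves all split subspaces invariant. Applying this to graphs, we see that the $h_i$ respect the intertwiners
\[
\col[I,0]\colon X+tZ\to Y^t,\qquad\col[\epsilon I,-tI]\colon X\to Y^t .
\]
The top blocks give $(h_3)_{11}=h_1$ and $\epsilon(h_3)_{11}-t(h_3)_{12}=\epsilon h_2$. That is,
\begin{equation}\label{eq:reg}
u(X+tZ)-u(X)=g_1(t)-g_2(t)+\frac t\epsilon\bigl(u(Y^t)-g_3(t)\bigr)_{12}.
\end{equation}
Setting $t=0$ gives $g_1(0)=g_2(0)$. Since $u$ is bounded, \eqref{eq:reg} shows that $u$ is continuous along every complex line, at every point of $\Omega$. In particular $u(Y^t)\to u(Y^0)$ as $t\to0$.

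Now \eqref{eq:reg} shows that $t\mapsto u(X+tZ)$ is real differentiable at $0$, with $\bar t$-derivative $\alpha(X)(Z)$. So $u-g$ is locally bounded on $\Omega_n$ and complex differentiable along every complex line. It is therefore holomorphic. Hence $u$ is smooth and $\bar\partial u=\alpha$.
\end{proof}

\begin{rem}
The constant cannot be improved. Take $d=1$, $\Omega=\{\|X\|<1\}$, and $\alpha(X)(Z)=Z^*$, so that $C=1$. On the first level every solution is $\bar z$ plus a holomorphic function. Integration over the circles $|z|=r$, $r\to1$, shows that its supremum norm is at least $1$.
\end{rem}

\section*{Earlier work on the Oka principle and on global nc function theory}

The commutative models for Theorems \ref{thm:domain}--\ref{thm:opalg} are the results of Grauert \cite{Gr}, Novodvorskii \cite{No}, and Taylor \cite{T3}. We do not give new proofs of them; the last two are used only in Corollary \ref{cor:comm}. In noncommutative geometry the name ``Oka principle'' is attached to a theorem of Bost \cite{Bo}. It says that certain dense subalgebras, consisting of analytic elements for a group action, have the K-theory of the ambient Banach algebra. In our setting $\cA$ is closed, and there is no group action.

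The closest antecedents of Theorem \ref{thm:opalg}(2) are the computations of Cuntz \cite{Cu} and Pimsner \cite{Pi}, which use homotopies specific to Toeplitz algebras. Pimsner obtains a KK-equivalence, which in his case is stronger than our conclusion. Classes of representations that are closed under restriction to invariant subspaces are the families of Agler's model theory \cite{Ag}. For the maximal $C^*$-cover see Blecher \cite{Bl}. We know of no earlier general comparison of its K-theory with that of $\cA$.

Global nc function theory has mostly been developed on domains $\{\|Q(X)\|<1\}$ with an analytic defining function $Q$. For polynomial $Q$, Agler and McCarthy \cite{AM} proved a realization formula together with corona and Oka--Weil theorems. On their domains, the conclusion of Lemma \ref{lem:inverse}(2) is a matrix form of that corona theorem. Ball, Marx, and Vinnikov \cite{BMV} extended the realization and interpolation theory to general $Q$. Pascoe \cite{Pa} proved a monodromy theorem and the existence of pluriharmonic conjugates for nc functions. For the present state of the classification of algebras of bounded nc functions, see Scherer, Shalit, Shamovich, and Suryawanshi \cite{SSSS}. As far as we know, the comparison of analytic with continuous nc bundles is new, and so are the estimates for the nc Cauchy--Riemann equation. We have not treated the algebra of all, possibly unbounded, analytic functions on an open nc domain, nor forms of degree greater than one.

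Several of our tools are borrowed. Lemma \ref{lem:linearize} is Higman's linearization trick \cite{Hi}. Linearization followed by a spectral splitting is also the plan of the Atiyah--Bott proof of periodicity \cite{AB}. Lemma \ref{lem:inertia} is the inertia theorem of Ostrowski and Schneider \cite{OS} in operator form.

Conditions (R) and (L) are modelled on the Widom--Devinatz criterion for the invertibility of a Toeplitz operator \cite{De}. Propositions \ref{prop:hereditary} and \ref{prop:dist} are relatives of Arveson's distance formula \cite{Ar}. Jury, Knese, and McCullough \cite{JKM}, following Agler, construct bounded functions from families of kernels that are closed under direct sums and compressions.

The first half of the proof of Proposition \ref{prop:disc} is a case of the geodesic convexity of invariant pseudoconvex domains; see Loeb \cite{Lo} and Fels \cite{Fe}. Lemma \ref{lem:weier} is in the spirit of Hadwin's asymptotic double commutant theorem \cite{Ha}. Step 4 in Section \ref{sec:dbar} adapts the argument with triangular matrices by which \cite{KVV} derives analyticity from boundedness.

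\end{document}
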